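\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\numberwithin{figure}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\CFL}{\widehat{\mathrm{CFL}}}
\newcommand{\HFL}{\widehat{\mathrm{HFL}}}
\newcommand{\Ann}{\mathcal{A}}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\arc}{arc}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\cost}{cost}
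\newcommand{\TB}{\overline{\mathrm{tb}}}
\newcommand{\SL}{\overline{\mathrm{sl}}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\g}{\mathbf{g}}

\begin{document}

\title{The braid index and the arc index of a knot are NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is a local comparison between the Floer complexes of a crossing and of its resolution, which also appears in the oriented skein relation of Petkova and Wong. We apply this comparison at many crossings of a knot. When the resulting bound on $\tau$ is sharp, we obtain an integer solution to the Bennequin inequalities of all sublinks of the resolved link. Using this, we prove that computing the braid index of a knot in $S^3$ is NP-hard, even for knots of genus one. We also prove NP-hardness for the arc index, the maximal Thurston--Bennequin number and the maximal self-linking number of a knot, and for the recognition of quasipositive and of strongly quasipositive knots.
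\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{braid index} $\br(K)$ of a knot $K \subset S^3$ is the least number of strands in a braid whose closure is $K$, and the \emph{arc index} $\arc(K)$ is the least size of a grid diagram for $K$. Both govern the cost of other computations. For example, the HOMFLY-PT polynomial can be computed in polynomial time for closed braids on a fixed number of strands \cite{MS}, and so can the Khovanov homology of closed $3$-braids \cite{KS}, while a grid diagram of size $n$ presents knot Floer homology by a complex with $n!$ generators \cite{MOS}. Both indices also belong to contact topology. Dynnikov and Prasolov \cite{DP} express them through the \emph{maximal self-linking numbers} $\SL$ and the \emph{maximal Thurston--Bennequin numbers} $\TB$, respectively, of the knot and its mirror.

It is natural to ask how hard these four invariants are to compute. The Jones polynomial is $\#\mathrm{P}$-hard \cite{JVW}, but lower bounds for geometrically defined invariants of knots in $S^3$ are scarce. Agol, Hass, and Thurston \cite{AHT} show that bounding the genus is NP-complete when the ambient manifold is part of the input. In $S^3$, the same problem lies in $\mathrm{NP} \cap \mathrm{coNP}$ \cite{AHT, Lac}. For links, the unlinking number \cite{dMRST, KT}, the four-ball Euler characteristic \cite{dMRST}, and the crossing number \cite{dMSS} are NP-hard. These reductions store their data in an unbounded number of components. To our knowledge, no hardness result was known for $\br$, $\arc$, $\SL$, or $\TB$, even for links.

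We prove that all four are NP-hard for knots. Knots are given by diagrams, and all reductions are polynomial-time many-one reductions from 3-SAT.

\begin{thm}
\label{thm:braid}
Given a knot $K \subset S^3$ and an integer $N$, it is NP-hard to decide whether $\br(K) \leq N$. This remains true for knots of genus one.
\end{thm}

\begin{thm}
\label{thm:arc}
Given a knot $K \subset S^3$ and an integer $N$, it is NP-hard to decide whether $\arc(K) \leq N$.
\end{thm}

\begin{thm}
\label{thm:contact}
Each of the following properties of a genus-one knot $K \subset S^3$ is NP-hard to decide:
\begin{enumerate}
\item $\TB(K) \geq 1$;
\item $\SL(K) \geq 1$;
\item $K$ is strongly quasipositive;
\item $K$ is quasipositive.
\end{enumerate}
\end{thm}

The difficulty with knots is that there is no obvious place to record a truth assignment. A transverse link has one self-linking number for each component, but once the components are joined, only a single number remains. We recover the individual numbers from Floer homology.

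We use a grading comparison that also appears in the oriented skein relation of Petkova and Wong \cite[Section~5]{PW}, which builds on \cite[Chapter~9]{OSS}. There, a crossing and its resolution are represented by two diagrams with the same generators and the same Maslov grading. The two Alexander gradings differ by $\pm 1/2$, according to whether a generator occupies one distinguished point. This comparison is local, so it can be made at any number of crossings of any knot. We show that in the extremal case, the knot retains information about the multi-grading of the resolved link.

To make this precise, write $|L|$ for the number of components of an oriented link $L$, and $\lk(L)$ for the sum of the linking numbers over unordered pairs of components. For a Seifert surface $S$, possibly disconnected, put
\[
  e(S) = \frac{\chi(S) - |\partial S|}{2} + \lk(\partial S).
\]

\begin{thm}
\label{thm:integral}
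Let $L = L_1 \cup \dots \cup L_n$ be obtained from a knot $K$ by the oriented resolution of $r$ crossings, and let $S$ be a Seifert surface for $L$. Then $2\tau(K) - 1 \leq r - \chi(S)$. If equality holds, then there are integers $d_1, \dots, d_n$ such that
\[
  \sum_{i=1}^n d_i = e(S) \qquad \text{and} \qquad \sum_{i \in I} d_i \geq e(S')
\]
for every nonempty $I \subset \{1, \dots, n\}$ and every Seifert surface $S'$ for $L_I = \bigcup_{i \in I} L_i$.
\end{thm}

\begin{rmk}
The surface $S'$ is allowed to meet $L \setminus L_I$. The displayed inequalities are the Bennequin inequalities for a transverse link whose components have self-linking numbers $-1 - 2d_i$. The bound on $\tau$ is known \cite{OSS, Cav}. The point of the theorem is that the $d_i$ can be taken to be integers, although no transverse representative of $L$ is given.
\end{rmk}

We construct a link for which this system of inequalities encodes a Boolean formula. Together with explicit Legendrian fronts, this proves that $\TB$ is NP-hard. The braid index and the arc index also depend on the mirror knot. We make that contribution computable by passing to a cable, for which the unoriented skein relation determines the extreme term of the Kauffman polynomial.

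\begin{rmk}
The phenomenon behind our link, that one component can sometimes be destabilized only at the expense of another, appears in work of Mohnke \cite{Moh} and of Ding and Geiges \cite{DG}. The fronts we use for negative crossings are standard; see \cite{EV}. The arc index of cables, and its relation to the braid index of doubles, are studied in \cite{LT} and \cite{Nut, DM}. The passage from the arc index to the braid index in Section~\ref{sec:indices} follows the method of the latter two papers.
\end{rmk}

\subsection*{Organization}
Section~\ref{sec:background} fixes conventions and states the published results that we use. Theorem~\ref{thm:integral} is proven in Section~\ref{sec:resolution}. In Section~\ref{sec:formula}, we associate a knot to a Boolean formula. Theorems~\ref{thm:braid}, \ref{thm:arc}, and \ref{thm:contact} are deduced in Section~\ref{sec:indices}.

\section{Background}
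\label{sec:background}

Links are oriented, and Seifert surfaces have no closed components. We write $m(K)$ for the mirror of $K$ and $-K$ for its reverse. The cable $K_{2,q}$ is the Seifert-framed $2$-parallel of $K$ with $q$ positive half twists added. We write $\Ann(K, f)$ for the annulus with core $K$ and framing $f$. Its boundary components, with the boundary orientation, have linking number $-f$. Plumbing a positive Hopf band to it along a cocore gives a genus-one surface, whose boundary is the twisted Whitehead double $\Wh(K, f)$. The determinant of $\Wh(K, f)$ is $|4f + 1|$.

\subsection{Fronts, grids, and braids}
\label{ssec:fronts}

At a crossing of a Legendrian front, the strand of smaller slope passes over. Hence a crossing is positive exactly when its two strands run in the same horizontal direction. The Thurston--Bennequin number of a front is its writhe minus half its number of cusps. The \emph{$n$-copy} of a front consists of $n$ small vertical translates of it. It represents the $n$-parallel in which each component is framed by its Thurston--Bennequin number.

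We draw braids from left to right and number the positions from top to bottom. The generator $\sigma_i$ is then an ordinary front crossing. A \emph{descending run} is a word $\sigma_i^{-1} \sigma_{i+1}^{-1} \cdots \sigma_j^{-1}$, and an \emph{ascending run} is a word $\sigma_j^{-1} \sigma_{j-1}^{-1} \cdots \sigma_i^{-1}$, where $i \leq j$. In either case, one \emph{moving strand} crosses several consecutive strands negatively. A run is represented by a front with two cusps on the moving strand and no other cusps, as in Figure~\ref{fig:runs}.

\begin{figure}[h]
\centering
\begin{tikzpicture}
  \draw (0,0.5) -- (3,0.5);
  \draw (0,1) -- (3,1);
  \draw[very thick] (0,1.5) -- (2.3,1.5);
  \draw[very thick] (2.3,1.5) to[out=180,in=0] (0.7,0);
  \draw[very thick] (0.7,0) -- (3,0);
  \begin{scope}[xshift=5cm]
    \draw (0,0.5) -- (3,0.5);
    \draw (0,1) -- (3,1);
    \draw[very thick] (0,0) -- (2.3,0);
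    \draw[very thick] (2.3,0) to[out=180,in=0] (0.7,1.5);
    \draw[very thick] (0.7,1.5) -- (3,1.5);
  \end{scope}
\end{tikzpicture}
\caption{Left: a descending run, in which the moving strand passes under. Right: an ascending run, in which it passes over.}
\label{fig:runs}
\end{figure}

The closure of an $n$-braid with exponent sum $w$ has self-linking number $w - n$. A knot is \emph{quasipositive} if it is the closure of a product of conjugates of the $\sigma_i$. It then bounds an oriented surface of Euler characteristic $n - w$ in the four-ball. It is \emph{strongly quasipositive} if it bounds an embedded braided surface made of parallel disks and positively half-twisted bands. This implies that it is quasipositive.

We use three facts about grid diagrams for a knot $K$.
\begin{itemize}
\item[(G1)] A grid diagram of size $n$ determines Legendrian representatives of $K$ and $m(K)$ whose Thurston--Bennequin numbers add up to $-n$. A suitable grid stabilization raises $n$ by one and lowers the first of these numbers by one \cite[Chapter~12]{OSS}.
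\item[(G2)] We have $\arc(K) = -\TB(K) - \TB(m(K))$ \cite{DP}.
\item[(G3)] If the representative of $K$ in (G1) has $\tb = f$, then $\Ann(K, f)$ is isotopic to a braided surface with $n$ disks and $n$ positive bands \cite{Rud92, Rud95}.
\end{itemize}

\subsection{Link polynomials}

We normalize the HOMFLY-PT polynomial by
\[
  v^{-1} P(L_+) - v P(L_-) = z P(L_0), \qquad P(\text{unknot}) = (v^{-1} - v)/z.
\]
We need the Kauffman polynomial only modulo $2$. Let $R(D) \in \F[a^{\pm 1}, z^{\pm 1}]$ be the regular isotopy invariant of unoriented diagrams that satisfies
\[
  R(D_+) + R(D_-) = z \bigl( R(D_0) + R(D_\infty) \bigr),
\]
is multiplied by $a$ when a positive kink is added, and takes the value $\delta = 1 + (a + a^{-1})/z$ on a circle. For a diagram $D$ of $L$ with writhe $w$, put $F(L) = a^{-w} R(D)$. Mirroring replaces $a$ by $a^{-1}$. We write $\deg_a$ for the largest exponent of $a$.
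\begin{itemize}
\item[(P1)] If $L$ is the closure of an $n$-braid with exponent sum $w$, then every exponent of $v$ in $P(L)$ lies in $[w - n, w + n]$ \cite{Mor, FW}.
\item[(P2)] Every Legendrian representative of a link $L$ satisfies $\deg_a F(L) \leq -\tb$ \cite{Rud90, Ng}.
\item[(P3)] For a knot $K$, we have Rudolph's congruence \cite{Rud90}
\[
  P(\partial \Ann(K, f))(v, z) \equiv 1 + v^{-2f} F(K)(v^{-2}, z^2) \pmod 2.
\]
\end{itemize}

\subsection{Link Floer homology}

All complexes are over $\F$. To a link $L = L_1 \cup \dots \cup L_n$, Ozsv\'ath and Szab\'o \cite{OS} associate a finite-dimensional complex $\CFL(L)$, well defined up to filtered homotopy equivalence. Each basis element has a Maslov grading $M$ and Alexander gradings
\[
  A_i \in \Z + \tfrac{1}{2} \lk(L_i, L \setminus L_i), \qquad i = 1, \dots, n.
\]
The differential lowers $M$ by one and does not raise any $A_i$. We put $A = \sum_i A_i$. The homology of the associated graded complex is $\HFL(L)$. The total homology is $E^{\otimes(n-1)}$, where $E$ has one generator in each of the Maslov gradings $0$ and $-1$.
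\begin{itemize}
\item[(H1)] Let $I$ be nonempty. If we keep only the filtrations $A_i$ with $i \in I$, then $\CFL(L)$ is filtered homotopy equivalent to $\CFL(L_I) \otimes E^{\otimes(n - |I|)}$, with each $A_i$ shifted up by $\frac{1}{2} \lk(L_i, L \setminus L_I)$ \cite[Proposition~7.1]{OS}.
\item[(H2)] If $S$ is a Seifert surface for $L$, then $\HFL(L)$ is supported where $A \leq (n - \chi(S))/2$; see \cite[Theorem~1.1]{Ni} and \cite[Theorem~1.1]{OS}.
\item[(H3)] Take a grid diagram of size $k$ for $L$, with markings $\OO$ and $\XX$. Let $C(\OO)$ be the complex generated by grid states, whose differential counts empty rectangles that miss $\OO$. Grade it by $M_\OO$ and filter it by
\[
  A = \tfrac{1}{2} (M_\OO - M_\XX - k + n).
\]
It is filtered homotopy equivalent to $\CFL(L) \otimes V^{\otimes(k - n)}$, where $V$ has generators in $(M, A)$-gradings $(0,0)$ and $(-1,-1)$ \cite{MOS, MOST}.
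\end{itemize}
Here, for a grid state $\g$ and a set of markings $\XX$,
\begin{equation}
\label{eq:maslov}
  M_\XX(\g) = \mathcal{I}(\g, \g) - \mathcal{I}(\g, \XX) - \mathcal{I}(\XX, \g) + \mathcal{I}(\XX, \XX) + 1,
\end{equation}
where $\mathcal{I}(T, T')$ counts the pairs in $T \times T'$ whose first point lies southwest of the second.

Call a cycle in $\CFL(L)$ \emph{generating} if it represents the nonzero homology class in Maslov grading $0$. Let $\tau(L)$ be the least $j$ such that some generating cycle is supported where $A \leq j$. This is Cavallo's extension \cite{Cav} of the Ozsv\'ath--Szab\'o invariant of knots. By (H3), it can be computed in the same way from $C(\OO)$. For a knot $K$, we use the following.
\begin{itemize}
\item[(T1)] We have $\TB(K) \leq \SL(K) \leq 2\tau(K) - 1$ \cite{Pla}.
\item[(T2)] For $s \geq 0$, we have $\tau(K_{2, 2s+1}) \leq 2\tau(K) + s + 1$ \cite{Hed09}.
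\item[(T3)] If $f \geq 2\tau(K)$, then $\tau(\Wh(K, f)) = 0$ \cite{Hed07}.
\end{itemize}

\section{The oriented resolution}
\label{sec:resolution}

We prove Theorem~\ref{thm:integral} in two steps. The local comparison at a crossing transfers sharpness from $K$ to $L$. We then find one basis element of the complex of $L$ that every generating cycle must contain.

The first lemma is known \cite{Cav}. We include its proof, which is the grid form of the grading computation in \cite[Section~5]{PW}.

\begin{lem}
\label{lem:local}
If $L'$ is obtained from $L$ by the oriented resolution of one crossing, then $2\tau(L) - |L|$ and $2\tau(L') - |L'|$ differ by at most one.
\end{lem}

\begin{proof}
The two links have grid diagrams of the same size $k$, with the same set $\OO$, whose remaining markings $\XX$ and $\YY$ agree outside the four squares around a lattice point $c$ \cite[Chapter~9]{OSS}. In these squares, one set, say $\XX$, occupies the northeast and southwest positions, and $\YY$ occupies the other two.

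We have $\mathcal{I}(\XX, \XX) = \mathcal{I}(\YY, \YY) + 1$. A lattice point other than $c$ has the same total number of markings to its northeast and southwest in both diagrams. The point $c$ has two more for $\XX$ than for $\YY$. By \eqref{eq:maslov},
\[
  M_\XX(\g) - M_\YY(\g) =
  \begin{cases}
    -1 & \text{if } c \in \g,\\
    1 & \text{if } c \notin \g.
  \end{cases}
\]
The graded complex $C(\OO)$ is common to the two diagrams. By (H3), the two numbers in the statement are obtained from the functions $M_\OO - M_\XX - k$ and $M_\OO - M_\YY - k$ by taking the maximum over the terms of a generating cycle, and then the minimum over generating cycles. These functions differ by one at every grid state, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Cancel, one at a time, the components of the differential of $\CFL(L)$ that preserve all of the $A_i$. This gives a filtered homotopy equivalent complex $C$, with underlying space $\HFL(L)$, whose differential strictly lowers $A$. Put $g = (n - \chi(S))/2$. By (H2), every basis element of $C$ has $A \leq g$. Thus
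\begin{equation}
\label{eq:taubound}
  \tau(L) \leq \frac{|L| - \chi(S)}{2},
\end{equation}
and this holds for any link and any Seifert surface. Applying Lemma~\ref{lem:local} $r$ times, we get
\[
  2\tau(K) - 1 \leq r + 2\tau(L) - n \leq r - \chi(S).
\]

Suppose that equality holds, so that $\tau(L) = g$. Choose a generating cycle in $C$. It contains a basis element $\xi$ with $A(\xi) = g$. No boundary contains $\xi$, since the differential strictly lowers $A$ and $g$ is the largest value of $A$. Any two generating cycles differ by a boundary. Therefore \emph{every} generating cycle contains $\xi$. Define
\[
  d_i = \tfrac{1}{2} \lk(L_i, L \setminus L_i) - A_i(\xi) \in \Z.
\]
Then $\sum_i d_i = \lk(L) - g = e(S)$.

Now fix $I$ and $S'$. By (H1), some generating cycle in $C$ is supported where
\[
  \sum_{i \in I} A_i \leq \tau(L_I) + \tfrac{1}{2} \lk(L_I, L \setminus L_I).
\]
This cycle contains $\xi$, so $\xi$ satisfies the same inequality. Using \eqref{eq:taubound} for $L_I$, we conclude that
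\[
  \sum_{i \in I} d_i = \lk(L_I) + \tfrac{1}{2} \lk(L_I, L \setminus L_I) - \sum_{i \in I} A_i(\xi) \geq \lk(L_I) - \tau(L_I) \geq e(S'). \qedhere
\]
\end{proof}

We will apply the theorem to a union of annuli. Let $\Lambda$ be an unoriented link with a framing $f$, and let $\Ann(\Lambda, f)$ be the union of the thin annuli $\Ann(Y, f(Y))$ over the components $Y$ of $\Lambda$.

\begin{lem}
\label{lem:annuli}
Suppose that the oriented resolution of $r$ crossings turns a knot $K$ into $\partial \Ann(\Lambda, f)$. Then $2\tau(K) - 1 \leq r$. If equality holds, then we can assign an integer $d(Y) \geq 0$ to each orientation of each component $Y$ of $\Lambda$, so that:
\begin{enumerate}
\item $d(Y) + d(-Y) = -1 - f(Y)$ whenever $Y$ is a component;
\item $\sum_{Y \subset \partial S'} d(Y) \geq e(S')$ whenever $S'$ is a Seifert surface for a sublink of $\Lambda$ with any orientation;
\end{enumerate}
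provided that the components of $\Lambda$ are unknotted.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:integral} with $S = \Ann(\Lambda, f)$, which has $\chi(S) = 0$. The two boundary components of the annulus around $Y$ are push-offs of $Y$ and $-Y$. Let $d(Y)$ and $d(-Y)$ be their integers. Every oriented sublink of $\Lambda$ is isotopic to the corresponding sublink of $\partial S$, which gives (2). A disk has $e = 0$, so $d(Y) \geq 0$.

The annulus around $Y$ has $e = -1 - f(Y)$, so $d(Y) + d(-Y) \geq -1 - f(Y)$. The four linking numbers between the boundaries of two different annuli add up to zero. Hence $e(S) = \sum_Y (-1 - f(Y))$. Since all the integers add up to $e(S)$, each of these inequalities is an equality.
\end{proof}

Finally, $e$ is additive under boundary connected sum. Indeed, this operation adds the values of $\lk$, and it lowers the sums of the Euler characteristics and of the numbers of boundary components by one each.

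\section{The knot associated to a formula}
\label{sec:formula}

Let $\varphi$ be a Boolean formula in conjunctive normal form, in which every clause has three literals on three distinct variables. Satisfiability of such formulas is NP-complete \cite{GJ}. The goal of this section is the following proposition.

\begin{prop}
\label{prop:main}
From $\varphi$, one can compute in polynomial time a diagram of a knot $K$ and an odd integer $t > 0$, of magnitude linear in the length of $\varphi$, with the following properties.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $K$ has a Legendrian representative with $\tb = t$.
\item If $\varphi$ is not satisfiable, then $2\tau(K) \leq t - 1$.
\end{enumerate}
\end{prop}

We first study the link attached to a single variable. We then glue these links into a framed link $(\Lambda, f)$, and join the boundary components of $\Ann(\Lambda, f)$ to form $K$.

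\subsection{The variables}

Consider the $4$-braid
\[
  \gamma = \sigma_3^{-1} \sigma_1^{-1} \sigma_2^{-1} \sigma_2^{-1} \sigma_1^{-1} \sigma_2^2 \, \sigma_3 \, \sigma_2^{-1} \sigma_3^2 \, \sigma_2,
\]
whose strands we name $\sx, \sa, \sy, \sbb$ from top to bottom. Table~\ref{tab:gamma} follows the strands through the word, and shows that $\gamma$ is pure.

\begin{table}[h]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
Start & $\sigma_3^{-1}$ & $\sigma_1^{-1}$ & $\sigma_2^{-1}$ & $\sigma_2^{-1}$ & $\sigma_1^{-1}$ & $\sigma_2^2$ & $\sigma_3$ & $\sigma_2^{-1}$ & $\sigma_3^2$ & $\sigma_2$\\
\hline
\textsf{xayb} & \textsf{xaby} & \textsf{axby} & \textsf{abxy} & \textsf{axby} & \textsf{xaby} & \textsf{xaby} & \textsf{xayb} & \textsf{xyab} & \textsf{xyab} & \textsf{xayb}\\
\hline
\end{tabular}
\medskip
\caption{The order of the strands after each factor of $\gamma$.}
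\label{tab:gamma}
\end{table}

The negative letters of $\gamma$ can be grouped into runs in two ways. Below each run, we record its moving strand and its direction:
\begin{align}
  \gamma &= \underbrace{\sigma_1^{-1}}_{\sa \uparrow} \,
            \underbrace{\sigma_3^{-1} \sigma_2^{-1}}_{\sbb \uparrow} \,
            \underbrace{\sigma_2^{-1} \sigma_1^{-1}}_{\sx \uparrow} \,
            \sigma_2^2 \, \sigma_3 \,
            \underbrace{\sigma_2^{-1}}_{\sy \uparrow} \,
            \sigma_3^2 \, \sigma_2, \label{eq:true}\\
  \gamma &= \underbrace{\sigma_3^{-1}}_{\sbb \uparrow} \,
            \underbrace{\sigma_1^{-1} \sigma_2^{-1}}_{\sx \downarrow} \,
            \underbrace{\sigma_2^{-1} \sigma_1^{-1}}_{\sx \uparrow} \,
            \sigma_2^2 \, \sigma_3 \,
            \underbrace{\sigma_2^{-1}}_{\sa \downarrow} \,
            \sigma_3^2 \, \sigma_2. \label{eq:false}
\end{align}
The first expression uses that $\sigma_1$ and $\sigma_3$ commute.

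Let $u$ be a variable of $\varphi$. Form a pure braid $\gamma_u$ from $\gamma$ by replacing $\sx$ with one blackboard-parallel strand for each occurrence of the literal $u$, and $\sy$ with one for each occurrence of $\neg u$. Let $n_u$ be its number of strands.

Take the $n_u$-copy of the front of the unknot with two cusps and no crossings. Insert $\gamma_u$ in a small box along the upper arcs, and call the resulting link $V_u$. Since that unknot has $\tb = -1$, the link $V_u$ is the closure of $\Delta^{-2} \gamma_u$, where $\Delta^2$ is the full twist. We orient $V_u$ as a closed braid. Its components are unknots. We call $\sa_u$ and $\sbb_u$ its \emph{anchors}, and the others its \emph{literal circles}.

Given a truth value for $u$, define the \emph{cost} of a literal circle as follows:
\[
\begin{array}{c|cc}
 & u \text{ true} & u \text{ false}\\
\hline
\text{copy of } \sx & 1 & 2\\
\text{copy of } \sy & 1 & 0
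\end{array}
\]
In both rows, the cost is larger by one when the literal is false than when it is true.

\begin{lem}
\label{lem:states}
For each truth value of $u$, an isotopy supported in the box carries $V_u$ to a front in which both anchors have $\tb = -2$ and each literal circle $Y$ has $\tb = -1 - \cost(Y)$.
\end{lem}

\begin{proof}
Use \eqref{eq:true} if $u$ is true and \eqref{eq:false} if $u$ is false. When we pass to $\gamma_u$, a run whose moving strand is an anchor remains a single run. If no strands are left for it to cross, we draw it as a plain zigzag. A run whose moving strand is $\sx$ or $\sy$ becomes one run for each copy of that strand. Draw the runs as in Figure~\ref{fig:runs}, and the positive letters as front crossings.

No component has a self-crossing. Hence a component that moves in $j$ runs has $\tb = -1 - j$. The numbers of runs for $(\sx, \sa, \sy, \sbb)$ are $(1,1,1,1)$ in \eqref{eq:true} and $(2,1,0,1)$ in \eqref{eq:false}.
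\end{proof}

The next lemma supplies the surfaces that will show these costs to be unavoidable.

\begin{lem}
\label{lem:surfaces}
Let $Y$ be a literal circle of $V_u$, and let $\epsilon$ be a sign.
\begin{enumerate}
\item If $Y$ is a copy of $\sx$, then each of $\epsilon \sa_u \cup (-\epsilon Y)$ and $\epsilon \sbb_u \cup (-\epsilon Y)$ has a Seifert surface with $e = 1$.
\item If $Y$ is a copy of $\sy$, then $\epsilon \sa_u \cup \epsilon \sbb_u \cup (-\epsilon Y)$ has a Seifert surface with $e = 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Reversing a surface does not change $e$, so we take $\epsilon = +$. Deleting strands from a full twist leaves a full twist.

(1) By Table~\ref{tab:gamma}, the strand $\sx$ crosses each of $\sa$ and $\sbb$ exactly twice in $\gamma$, both times negatively. So each of the two sublinks is the closure of $\sigma_1^{-4}$. After reversing $Y$, the linking number is $2$, and Seifert's algorithm gives four disks and four bands. Thus $e = (0 - 2)/2 + 2 = 1$.

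(2) By Table~\ref{tab:gamma}, deleting $\sx$ from $\gamma$ leaves the braid
\[
  \gamma' = \sigma_2^{-1} \sigma_1^2 \sigma_2 \cdot \sigma_1^{-1} \sigma_2^2 \sigma_1 = \sigma_1 \sigma_2^2 \sigma_1^{-2} \sigma_2^2 \sigma_1
\]
on the strands $(\sa, \sy, \sbb)$. Here we used $\sigma_2^{-1} \sigma_1^2 \sigma_2 = \sigma_1 \sigma_2^2 \sigma_1^{-1}$. Move the initial letters $\sigma_1 \sigma_2$ to the end. Since $\sigma_2 \sigma_1^2 \sigma_2 = \sigma_1^{-2} \Delta^2$, we obtain the conjugate braid
\[
  \sigma_2 \sigma_1^{-2} \sigma_2 \cdot \sigma_2 \sigma_1^2 \sigma_2 = \sigma_2 \sigma_1^{-2} \sigma_2 \sigma_1^{-2} \Delta^2,
\]
in which $\sy$ starts in the first position. Our sublink is therefore the closure of $\sigma_2 \sigma_1^{-2} \sigma_2 \sigma_1^{-2}$, with $Y$ as the first strand.

After reversing $Y$, each of the three linking numbers is $1$. In Seifert's algorithm, the four crossings $\sigma_1^{-1}$ are resolved into turnbacks, and the two crossings $\sigma_2$ into parallel arcs. This gives four circles in the first two positions and one circle in the third. Thus $\chi = 5 - 6 = -1$, and $e = (-1 - 3)/2 + 3 = 1$.
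\end{proof}

\subsection{The clauses}
\label{ssec:clauses}

Stack the diagrams of the links $V_u$ vertically, in disjoint balls. Outside the boxes, each component has one right cusp. Pull each of these cusps out of its ball to the right, forming a thin \emph{finger} that consists of two nearby, oppositely oriented strands. Permute the fingers, by letting adjacent fingers cross in the front, until the three fingers of each clause are consecutive. At each such crossing, one finger passes entirely over the other.

For each clause $C$, insert one front crossing between the lower strand of its first finger and the upper strand of its second. Insert another between the lower strand of the second finger and the upper strand of the third. This joins three literal circles $Y_1, Y_2, Y_3$ by two half-twisted bands into one component, which we also call $C$. An orientation of $C$ restricts to $\pm(Y_1, -Y_2, Y_3)$, and both new crossings are positive. End the second and third fingers in their cusps. Continue the first finger of each clause, and the finger of each anchor, horizontally into a half-plane $W$ at the far right, and end them there.

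Call the resulting link $\Lambda$, and let $\ell = |\Lambda|$. Its diagram is a front outside the boxes, and each component meets $W$ in a single arc. Define a framing by
\[
  f(\sa_u) = f(\sbb_u) = -2, \qquad f(C) = -3 - \pi(C),
\]
where $\pi(C)$ is the number of unnegated literals in $C$. For any truth assignment,
\begin{equation}
\label{eq:cost}
  \cost(Y_1) + \cost(Y_2) + \cost(Y_3) = \pi(C) + \#\{\text{false literals in } C\}.
\end{equation}

We record one property of $\Lambda$. Let $u_1, u_2, u_3$ be the variables of $C$, and consider the sublink formed by $C$ and their six anchors. The fingers of the anchors can be retracted into their balls. After that, each of the three balls has boundary meeting the sublink in two points. The part of $C$ outside the balls runs along the edge of an embedded disk, made of three thin strips and two bands. Therefore:
\begin{equation}
\label{eq:sum}
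\parbox{0.82\textwidth}{This sublink is the connected sum of the three links $\sa_{u_j} \cup \sbb_{u_j} \cup Y_j \subset V_{u_j}$ along the components $Y_j$.}
\end{equation}
In particular, every component of $\Lambda$ is unknotted.

\subsection{The knot}

Double the diagram of $\Lambda$ to a diagram of $\partial \Ann(\Lambda, f)$. We use the $2$-copy in $W$, and place the twists that correct the framing outside $W$. To the left of the cusps, $W$ now contains $4\ell$ horizontal strands, which we number from the top. Strands $4i - 3$ and $4i - 1$ lie on one boundary component of the $i$th annulus, and strands $4i - 2$ and $4i$ lie on the other.

Orient each annulus so that strand $4i - 3$ points to the right. Then strand $4i$ also points to the right, while strands $4i - 2$ and $4i - 1$ point to the left. Hence strands $2j$ and $2j + 1$ point in the same direction for $j = 1, \dots, 2\ell - 1$. Insert one front crossing, which is positive, between each of these pairs.

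These crossings connect the $2\ell$ components in the pattern of a path, so the result is a knot. This is $K$, and we put $t = 2\ell - 1$. The oriented resolution of the $t$ new crossings returns $\partial \Ann(\Lambda, f)$. The diagram of $K$ can be written down in polynomial time, and no truth assignment enters its definition.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
(1) Choose a satisfying assignment, and apply Lemma~\ref{lem:states} in every box. This gives a front for $\Lambda$ in which the anchors have $\tb = -2$. The four crossings where two fingers meet have signs that add up to zero. Thus, by \eqref{eq:cost}, each clause has
\[
  \tb(C) = 2 + \sum_{j=1}^3 \bigl( -1 - \cost(Y_j) \bigr) \geq -1 - \pi(C) - 2 = f(C).
\]
Add zigzags outside $W$ until $\tb(C) = f(C)$.

The new front is smoothly isotopic to $\Lambda$ by an isotopy that fixes everything over $W$. Each component has only one arc outside $W$, so a push-off that is prescribed over $W$ is determined, relative to $W$, by its framing. Hence the $2$-copy of the new front is isotopic to our diagram of $\partial \Ann(\Lambda, f)$ relative to $W$. Inserting the $t$ crossings in $W$ therefore gives a front for $K$.

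The oppositely oriented $2$-copy of any front has $\tb = 0$. Indeed, each crossing becomes four crossings with signs adding up to zero, and each cusp becomes two cusps and one positive crossing. So our front for $K$ has $\tb = t$.

(2) By Lemma~\ref{lem:annuli}, we have $2\tau(K) - 1 \leq t$. As $t$ is odd, it suffices to show that equality implies that $\varphi$ is satisfiable. Assume equality, and let $d$ be as in that lemma.

For an anchor $Z$, the non-negative integers $d(Z)$ and $d(-Z)$ add up to $1$. So exactly one orientation of each anchor has $d = 0$. Call it the \emph{free} orientation. Let $\epsilon_u \sa_u$ and $\epsilon'_u \sbb_u$ be the free orientations, and declare $u$ to be true exactly when $\epsilon_u = \epsilon'_u$.

We claim that for each literal circle $Y$ of $V_u$, there are Seifert surfaces $S(Y)$ and $S(-Y)$ with the following properties. The boundary of $S(\pm Y)$ consists of $\pm Y$ and a possibly empty set of freely oriented anchors of $V_u$, and
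\begin{equation}
\label{eq:claim}
  e(S(Y)) + e(S(-Y)) = \cost(Y).
\end{equation}
There are four cases.
\begin{itemize}
\item If $Y$ is a copy of $\sx$ and $u$ is true, take for $S(-\epsilon_u Y)$ the surface from Lemma~\ref{lem:surfaces}(1) involving $\sa_u$. Take a disk for $S(\epsilon_u Y)$. The sum is $1$.
\item If $Y$ is a copy of $\sx$ and $u$ is false, then $\epsilon'_u = -\epsilon_u$. Take the surface involving $\sa_u$ for $S(-\epsilon_u Y)$, and the surface involving $\sbb_u$ for $S(-\epsilon'_u Y)$. The sum is $2$.
\item If $Y$ is a copy of $\sy$ and $u$ is true, take the surface from Lemma~\ref{lem:surfaces}(2) for $S(-\epsilon_u Y)$, and a disk for $S(\epsilon_u Y)$. The sum is $1$.
\item If $Y$ is a copy of $\sy$ and $u$ is false, take two disks. The sum is $0$.
\end{itemize}
This proves the claim.

Now let $C$ be a clause, oriented as $(Y_1, -Y_2, Y_3)$. By \eqref{eq:sum}, a boundary connected sum of $S(Y_1)$, $S(-Y_2)$, and $S(Y_3)$ is a Seifert surface for the union of $C$ with some freely oriented anchors. These anchors have $d = 0$, and $e$ is additive. Lemma~\ref{lem:annuli}(2) therefore gives the first of the inequalities
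\begin{align*}
  d(C) &\geq e(S(Y_1)) + e(S(-Y_2)) + e(S(Y_3)),\\
  d(-C) &\geq e(S(-Y_1)) + e(S(Y_2)) + e(S(-Y_3)),
\end{align*}
and the second is obtained in the same way. Add them, and use Lemma~\ref{lem:annuli}(1), \eqref{eq:claim}, and \eqref{eq:cost}. We get
\[
  2 + \pi(C) = d(C) + d(-C) \geq \pi(C) + \#\{\text{false literals in } C\}.
\]
Thus every clause has at most two false literals, and $\varphi$ is satisfied.
\end{proof}

\section{The arc index and the braid index}
\label{sec:indices}

By (T1), Proposition~\ref{prop:main} already shows that $\TB$ and $\SL$ are NP-hard. To reach the two indices, we must also control the mirror. The following lemma does this for a cable of an arbitrary knot.

\begin{lem}
\label{lem:mirror}
Suppose that a knot $K'$ has a Legendrian representative with $\tb = -s$, where $s > 0$, and put $q = 2s + 1$. Then
\[
  \deg_a F(K'_{2,-q}) = 2q \qquad \text{and} \qquad \TB(K'_{2,-q}) = -2q.
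\]
\end{lem}

\begin{proof}
The $2$-copy of the given front, with parallel orientations, represents $K'_{2,-2s}$ and has $\tb = -4s$. Inserting a positive crossing between the copies gives $K'_{2,-2s+1}$ with $\tb = -4s + 1$. Inserting instead a run of length one gives $K'_{2,-q}$ with $\tb = -4s - 2 = -2q$.

Take a diagram of $K'$ with writhe zero. Let $R_j$ be the value of $R$ on its blackboard $2$-parallel with $j$ half twists added, so that $R_j = a^j F(K'_{2,j})$. By (P2), applied to the first two fronts,
\[
  \deg_a R_{-2s} \leq 2s \qquad \text{and} \qquad \deg_a R_{-2s+1} \leq 2s.
\]
Apply the skein relation at one further crossing placed next to $-2s$ half twists. The turnback resolution is a diagram of the unknot. Its two strands are oppositely oriented, so its writhe is $2s$. Hence
\[
  R_{-2s-1} = R_{-2s+1} + z R_{-2s} + z a^{2s} \delta.
\]
The last summand has leading term $a^{2s+1}$, which the other two cannot cancel. Therefore $\deg_a R_{-q} = q$, and $\deg_a F(K'_{2,-q}) = 2q$. Now (P2) gives $\TB(K'_{2,-q}) \leq -2q$, and the third front attains this bound.
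\end{proof}

Given $\varphi$, let $K$ and $t$ be as in Proposition~\ref{prop:main}. Convert the diagram of $m(K)$ into a front, by rotating its crossings into front position and replacing vertical tangencies with cusps. Add zigzags until its Thurston--Bennequin number $-s$ satisfies $s > t$. This takes polynomial time, and $s$ has polynomial magnitude. Put
\[
  q = 2s + 1, \qquad h = q + 2t, \qquad N = 2q - h, \qquad J = K_{2,q}, \qquad D = \Wh(J, h).
\]
Note that $h$ is odd and positive, and that $N = q - 2t \geq 3$. Diagrams of $J$ and $D$ can be computed in polynomial time. Since $m(J) = m(K)_{2,-q}$, Lemma~\ref{lem:mirror} gives
\begin{equation}
\label{eq:mirror}
  \deg_a F(m(J)) = 2q, \qquad \TB(m(J)) = -2q.
\end{equation}

\begin{lem}
\label{lem:cable}
If $\varphi$ is satisfiable, then $\TB(J) \geq h$. Otherwise, $2\tau(J) \leq h - 1$.
\end{lem}

\begin{proof}
In the first case, take the $2$-copy of a front for $K$ with $\tb = t$, with parallel orientations, and insert $q - 2t$ positive crossings. This is a front for $J$ with $\tb = 4t + (q - 2t) = h$. In the second case, (T2) and Proposition~\ref{prop:main} give
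\[
  2\tau(J) \leq 4\tau(K) + 2s + 2 \leq 2t + 2s = h - 1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
By (G2) and \eqref{eq:mirror}, we have $\arc(J) = 2q - \TB(J)$. Thus $\arc(J) \leq N$ if and only if $\TB(J) \geq h$. By Lemma~\ref{lem:cable} and (T1), this holds if and only if $\varphi$ is satisfiable.
\end{proof}

We turn to the knot $D$. Its determinant is $4h + 1 \equiv 5 \pmod 8$, which is not a square. Hence $D$ is not slice, and in particular its genus is exactly one.

\begin{lem}
\label{lem:double}
The knot $D$ has the following properties.
\begin{enumerate}
\item Every $n$-braid with exponent sum $w$ and closure $D$ satisfies $w + n \geq 2N + 1$.
\item If $\varphi$ is satisfiable, then $D$ is the closure of a strongly quasipositive $N$-braid, and $\TB(D) \geq 1$.
\item If $\varphi$ is not satisfiable, then $\SL(D) \leq -1$.
\end{enumerate}
\end{lem}

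\begin{proof}
(1) By (P3),
\[
  P(\partial \Ann(J, h)) \equiv 1 + v^{-2h} F(m(J))(v^2, z^2) \pmod 2.
\]
We have $4q - 2h = 2N > 0$. So by \eqref{eq:mirror}, the coefficient of $v^{2N}$ in $P(\partial \Ann(J, h))$ is nonzero. Changing a crossing of the positive clasp of $D$ gives the unknot, and resolving it gives $\partial \Ann(J, h)$. Thus
\[
  P(D) = (v - v^3)/z + v z \, P(\partial \Ann(J, h)).
\]
As $2N + 1 > 3$, the coefficient of $v^{2N+1}$ in $P(D)$ is nonzero. Now apply (P1).

(2) Take a grid diagram for $J$ of size $\arc(J) = 2q - \TB(J)$. By (G1) and (G2), both of its Legendrian knots have maximal Thurston--Bennequin number. By Lemma~\ref{lem:cable}, we have $\TB(J) - h \geq 0$. Stabilizing this many times as in (G1), we obtain a grid diagram of size $N$ whose representative of $J$ has $\tb = h$.

By (G3), the annulus $\Ann(J, h)$ is a braided surface with $N$ disks and $N$ positive bands. Replacing one band by two parallel copies of it plumbs a positive Hopf band along a cocore. This presents $D$ as the closure of a strongly quasipositive $N$-braid.

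Next, take the oppositely oriented $2$-copy of a front for $J$ with $\tb = h$. It has $\tb = 0$. Replace a short segment of its two strands by a pair of interlocking cusps. This adds two cusps and two positive crossings, and gives the usual front for $\Wh(J, h)$, with $\tb = 1$.

(3) By Lemma~\ref{lem:cable} and (T3), we have $\tau(D) = 0$. Now apply (T1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:braid}]
If $\varphi$ is satisfiable, then $\br(D) \leq N$ by Lemma~\ref{lem:double}(2). If it is not, then by Lemma~\ref{lem:double}(1) and (3), every $n$-braid with exponent sum $w$ and closure $D$ satisfies
\[
  w + n \geq 2N + 1 \qquad \text{and} \qquad w - n \leq -1.
\]
Subtracting, we get $n \geq N + 1$. Thus the genus-one knot $D$ has $\br(D) \leq N$ if and only if $\varphi$ is satisfiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
If $\varphi$ is satisfiable, then $D$ has all four properties, by Lemma~\ref{lem:double}(2) and (T1).

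Suppose that $\varphi$ is not satisfiable. Then $\TB(D) \leq \SL(D) \leq -1$. If $D$ were the closure of a quasipositive $n$-braid with exponent sum $w$, it would bound a connected oriented surface in the four-ball with Euler characteristic $n - w \geq -\SL(D) \geq 1$. This surface would be a disk, but $D$ is not slice. So $D$ is not quasipositive, and hence not strongly quasipositive. Thus $D$ has none of the four properties.
\end{proof}

\end{document}
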